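\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}

\newcommand{\nc}{\newcommand}
\nc{\bC}{\mathbb C}\nc{\bD}{\mathbb D}\nc{\bN}{\mathbb N}
\nc{\bP}{\mathbb P}\nc{\bQ}{\mathbb Q}\nc{\bZ}{\mathbb Z}
\nc{\cB}{\mathcal B}\nc{\cK}{\mathcal K}\nc{\cL}{\mathcal L}\nc{\cM}{\mathcal M}
\nc{\cO}{\mathcal O}\nc{\cP}{\mathcal P}\nc{\cV}{\mathcal V}
\nc{\g}{\mathfrak g}\nc{\ft}{\mathfrak t}\nc{\fs}{\mathfrak s}\nc{\fu}{\mathfrak u}
\nc{\fd}{\mathfrak d}\nc{\fM}{\mathfrak M}\nc{\fN}{\mathfrak N}\nc{\fH}{\mathfrak H}
\nc{\sH}{\mathsf H}\nc{\sS}{\mathsf S}\nc{\bk}{\mathbf k}
\nc{\al}{\alpha}\nc{\be}{\beta}\nc{\ga}{\gamma}\nc{\la}{\lambda}
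\nc{\La}{\Lambda}\nc{\om}{\omega}\nc{\ka}{\kappa}
\nc{\Gr}{\mathrm{Gr}}\nc{\oGr}{\overline{\mathrm{Gr}}{}}
\nc{\Hom}{\operatorname{Hom}}\nc{\Ext}{\operatorname{Ext}}
\nc{\ch}{\operatorname{ch}}\nc{\res}{\operatorname{res}}\nc{\sh}{\operatorname{sh}}
\nc{\rr}{\mathbf r}

\begin{document}

\title{Purity and Kazhdan--Lusztig algorithm in the coherent Satake category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the category of equivariant perverse coherent sheaves on the affine Grassmannian of a simply-laced group is mixed: extensions between suitably normalized simple objects have strictly positive loop rotation weight. We show that the classes of simple objects are obtained from the quantum Q-system by a Kazhdan--Lusztig algorithm, and we compute them in terms of moduli spaces of framed quiver representations. A Kazhdan--Lusztig description of this basis was previously known in type A.
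\end{abstract}

\maketitle

\section*{Introduction}

\subsection{}
Let $G$ be a complex reductive group and $\Gr$ its affine Grassmannian. The coherent Satake category $\cP$ consists of perverse coherent sheaves on $\Gr$, equivariant under $G(\cO)$ and loop rotation. It was introduced in \cite{BFM}, where the classes of its simple objects $\cP_{\la,\mu}$ were proposed as the canonical basis of the equivariant K-theory of $\Gr$.

For constructible sheaves, what makes such a basis computable is purity. It restricts extensions between simple objects and leads to the Kazhdan--Lusztig algorithm. No general purity theorem is available for coherent IC sheaves. On the nilpotent cone, a Kazhdan--Lusztig description of their classes was conjectured in \cite{Ost} and proved in \cite{Bez}. For $G=GL_n$, the basis of simple objects of $\cP$ was identified in \cite{FF} with a dual canonical basis of affine type $A_1$, as conjectured in \cite{CW}. See \cite{DKr} for recent results on resolutions of affine Schubert varieties, again in type A. These works use the relation between the affine Grassmannian of $GL_n$ and nilpotent cones, which is absent in types D and E.

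In this paper we prove purity in all simply-laced types. The assumptions on $G$ are listed in Subsection \ref{notations}; see also Remark \ref{other groups}. Let $q$ denote the shift of the loop rotation grading. We normalize $\cP_{\la,\mu}$ by an explicit condition on its fiber at $t^\la$.

\begin{thma}
(See Theorem \ref{purity}) One has $\Ext^1(\cP_{\la,\mu},q^n\cP_{\la',\mu'})=0$ for $n\le 0$. Hence every object of $\cP$ has a canonical weight filtration with semisimple layers.
\end{thma}

\subsection{}
Our starting point is the work of Dumanski \cite{Dum}. Let $\cP_{i,\ell}$ be the $\ell$-th power of the determinant line bundle on the $i$-th fundamental Schubert variety. Dumanski related convolutions of these objects to Feigin--Loktev fusion products, and deduced that they fit into exact triples lifting the Q-system. We show that these triples determine the classes of \emph{all} simple objects.

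Let $X^a$ run over the monomials in $\cP_{i,0}$, $\cP_{i,1}$ and invertible objects. Here $a$ lies in a cone $\Gamma^+$ in a lattice $\Gamma$. Let $Y^b$ be the monoidal dual of $X^b$. It is a monomial in another seed of the Q-system. The simple objects $\cP_{\la,\mu}$ can be relabeled as $L_g$, $g\in\Gamma$.

\begin{thmb}
(See Theorem \ref{KL} for precise statement) The classes $[L_g]$ are bar-invariant, and up to a power of $q$,
\[
[X^a\star Y^b]\in[L_{a-b}]+\sum_{g\ne a-b}q\bN[q]\,[L_g].
\]
Thus they are computed from the quantum Q-system by the Kazhdan--Lusztig algorithm.
\end{thmb}

This is the counterpart for $\cP$ of Nakajima's algorithm \cite{Nak} for simple modules over the quantum loop group. Standard objects of the form $X^a\star Y^b$ come from Qin's construction of triangular bases \cite{Qin}.

Theorem B follows from a geometric character formula. Let $Q$ be the quiver of the Q-system. Let $\pi:\fM(v;a,b)\to\fM_0(v;a,b)$ be the map from the moduli space of stable framed representations of $Q$ to the affine quotient. No relations are imposed on the representations.

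\begin{thmc}
(See Theorem \ref{character} for precise statement) The coefficients of the Laurent expansion of $[L_{a-b}]$ in the classes $[\cP_{i,0}]$, $[\cP_{i,1}]$ are the graded multiplicities of the skyscraper sheaf at the origin in the complexes $R\pi_*\bQ[\dim\fM(v;a,b)]$.
\end{thmc}

\subsection{}
Let us describe the method. We invert the monomials $X^a$ on one side. Since they are Cohen--Macaulay sheaves, there are very few extensions between them, and the localized category is the category of modules over an algebra with explicit generators. Using rigidity and deformations along the curve, we map these modules to the shuffle algebra of $Q$. This identifies simple objects with images of intersection forms on $\fM(v;a,b)$, where the decomposition theorem applies. The oriented cycles of $Q$ produce extra strata in $\fM_0$, and we show that they do not contribute.

Several ingredients come from earlier work. The calculus of r-matrices is due to \cite{KKKO1,KKKO2} and was established for $\cP$ in \cite{CW}. Reading Laurent expansions from products with large monomials is an idea of \cite{KK}. The shuffle algebra is the cohomological Hall algebra of \cite{KS}, whose action on framed moduli is studied in \cite{Fra}. A relation between line defects and bimodules over such algebras was conjectured in \cite{GGL}. Our use of transversal slices follows \cite{Nak}.

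We do not treat non-simply-laced groups, since the results of \cite{Dum} that we need are stated in the simply-laced case.

\subsection{}
The paper has four sections.

In Section 1 we fix the notation, normalize the simple objects, and establish basic properties of monomials.

In Section 2 we study the localized category and relate it to the shuffle algebra (Corollary \ref{shuffle}).

In Section 3 we prove the required facts on framed quiver moduli. This section does not use $\cP$.

In Section 4 we prove the main results (Theorems \ref{character}, \ref{KL} and \ref{purity}).

\section{Generalities}

\subsection{Notations}\label{notations}
Let $\g$ be a simple Lie algebra of type ADE, with Dynkin vertices $I$, Coxeter number $h$, and involution $i\mapsto i^*$ induced by $-w_0$. We write $i\sim j$ for adjacent vertices. Let $G$ be a connected reductive group with connected center, whose derived group is the simply connected group $G^{sc}$ of $\g$. Examples are $GL_n$ and, in any type, $(G^{sc}\times T^{sc})/Z(G^{sc})$.

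Let $T\subset G$ be a maximal torus, with Lie algebra $\ft$, cocharacter lattice $P^\vee$ and character lattice $P$. Choose $\om_i^\vee\in P^\vee$ and $\om_i\in P$ dual to the simple roots and coroots, and put $\rho=\sum\om_i$. The lattice $\Gamma=P^\vee\oplus P$ carries the skew form
\[
\{(\la,\mu),(\la',\mu')\}=\langle\la,\mu'\rangle-\langle\la',\mu\rangle.
\]
Put $K=I\times\{0,1\}$ and
\[
\ga_{(i,\ell)}=(\om_i^\vee,\ell\om_i),\qquad \be_{(i,0)}=(\al_i^\vee,\al_i),\qquad \be_{(i,1)}=(-\al_i^\vee,0),\qquad m_k(\ga)=\{\ga,\be_k\}.
\]
Then $m_k(\ga_j)=\delta_{jk}$. Let $\Gamma^+$ be the cone where all $m_k\ge0$. We call $\ga$ \emph{deep} if all $m_k(\ga)\ge2$. Put $\ka=\sum_k\ga_k$ and $\delta_i=\be_{(i,0)}+\be_{(i,1)}=(0,\al_i)$. For $v\in\bN^K$ put $\be_v=\sum v_k\be_k$ and $|v|=\sum v_k=\{\ka,\be_v\}$. We identify $k\in K$ with the corresponding basis vector of $\bN^K$.

The quiver $Q$ has vertex set $K$, two arrows $(i,1)\to(i,0)$ for each $i$, and one arrow $(i,0)\to(j,1)$ whenever $i\sim j$. If $n_{kl}$ is the number of arrows $k\to l$, then $m_k(\be_l)=n_{kl}-n_{lk}$.

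\subsection{Coherent Satake category}\label{satake}
Let $\cK=\bC((t))$, $\cO=\bC[[t]]$ and $\Gr=G(\cK)/G(\cO)$. We let $s\in\bC^\times$ act by $g(t)\mapsto g(s^2t)$. Let $\cP$ be the category of $G(\cO)\rtimes\bC^\times$-equivariant perverse coherent sheaves on $\Gr$, and $q$ the twist by the tautological character of $\bC^\times$. A \emph{shift} always means a power of $q$.

We recall some facts from \cite{AB,BFM,CW}. The category $\cP$ has finite length, and the convolution $\star$ is exact. The Grothendieck--Serre duality $\bD$ preserves $\cP$ and commutes with $\star$. The category is rigid: the two duals of $M$ are $\bD(M^*)$ and $(\bD M)^*$, where $*$ is induced by inversion in $G(\cK)$. Put $d_\la=\frac12\dim\Gr^\la$. Simple objects are the minimal extensions of irreducible equivariant vector bundles on the orbits $\Gr^\la$, placed in degree $-d_\la$. An object supported on $\oGr^\la$ lies in degrees $\ge-d_\la$. We call an object a \emph{sheaf} if it lies in a single cohomological degree.

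The stabilizer of $t^\la$ in $G(\cO)$ has Lie algebra
\[
\fs=\ft[[t]]\oplus\bigoplus_\al t^{\max(0,\langle\la,\al\rangle)}\g_\al[[t]].
\]
The cocharacter $\eta_\la(s)=(s^{-\la},s)$ of $T\times\bC^\times$ acts on $t^n\g_\al$ with weight $2n-\langle\la,\al\rangle$. It centralizes the Levi factor of the stabilizer. Let $\cP_{\la,\mu}$ be the simple object with support $\oGr^\la$ whose fiber at $t^\la$ has highest weight $\mu$, normalized so that
\begin{equation}\label{normalization}
\eta_\la\text{ acts on this fiber with weight }\langle\la,\rho\rangle.
\end{equation}
We say that $q^n\cP_{\la,\mu}$ has \emph{weight} $n$.

The convolution morphism is an isomorphism over $\Gr^{\la+\la'}$, so the fiber of $\cP_{\la,\mu}\star\cP_{\la',\mu'}$ at $t^{\la+\la'}$ is the tensor product of the two fibers. The element $\eta_{\la+\la'}(s)$ acts on the factors as $s^{-\la'}\eta_\la(s)$ and $s^{\la}\eta_{\la'}(s)$. On a product of vectors of $T$-weights $\nu,\nu'$ it therefore has weight
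\begin{equation}\label{top fiber}
\langle\la+\la',\rho\rangle+\{(\la,\nu),(\la',\nu')\}.
\end{equation}

Put $\cP_{i,\ell}=\cP_{\om_i^\vee,\ell\om_i}$. Its underlying sheaf is the power $\cL^\ell$ of the determinant line bundle on $\oGr^{\om_i^\vee}$. The dualizing sheaf of a spherical Schubert variety is $\cL^{-h}$. Hence the two duals of $\cP_{i,\ell}$ are $\cP_{i^*,\ell-h}$ and $\cP_{i^*,\ell+h}$, up to invertible objects.

Up to a constant depending on the connected component of $\Gr$, tensoring by $\cL$ preserves weights and $\bD$ negates them. Indeed, up to such a constant, $T\times\bC^\times$ acts on the fiber of $\cL$ at $t^\la$ by the character $((\la,\cdot),(\la,\la))$, where $(\,,)$ is the basic form. This character is trivial on $\eta_\la$. Also, $\eta_\la$ acts on the fiber of the canonical bundle of $\Gr^\la$ with weight $2d_\la$.

\subsection{Renormalized r-matrices}
By \cite[Sections 4, 5]{CW}, to nonzero $M,N\in\cP$ one attaches an integer $\La(M,N)$ and a nonzero morphism $\rr_{M,N}:q^{2\La(M,N)}M\star N\to N\star M$. Put $\fd(M,N)=\La(M,N)+\La(N,M)$. Then $\fd\ge0$, and the following holds.
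\begin{itemize}
\item[(R1)] $\La$ does not increase when an argument is replaced by a nonzero subobject or quotient. If it stays the same, the new r-matrix is induced by the old one.
\item[(R2)] $\La(M,N\star N')\le\La(M,N)+\La(M,N')$. If the composition of $\rr_{M,N}$ and $\rr_{M,N'}$ is nonzero, then it equals $\rr_{M,N\star N'}$ and equality holds. The same is true in the first argument.
\item[(R3)] Let $L$ be simple and $S$ be real, that is, $S\star S$ is simple. Then $S\star L$ and $L\star S$ have simple heads and socles. Each of $\rr_{S,L}$, $\rr_{L,S}$ identifies the head of its source with the socle of its target. The object $S\star L$ is simple if and only if $\fd(S,L)=0$.
\end{itemize}
The next lemma is the version for $\cP$ of \cite[Theorem 4.1.1]{KKKO2}.

\begin{lem}\label{decrease}
Let $S$ be real and $L$ simple, with $S\star L$ not simple. Every composition factor $L'$ of the radical of $S\star L$ has $\La(S,L')<\La(S,L)$. Every composition factor $L'$ of $S\star L$ has $\fd(S,L')<\fd(S,L)$.
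\end{lem}
\begin{proof}
The map $\rr_{S,S}$ is a nonzero scalar and $\La(S,S)=0$. By (R2), $\La(S,S\star L)=\La(S,L)$, and $\rr_{S,S\star L}$ is proportional to $\mathrm{id}\star\rr_{S,L}$. By (R3) it vanishes on $S\star Z$ for every proper subobject $Z$. Hence $\La(S,Z)<\La(S,L)$ by (R1). In the same way $\La(Z,S)<\La(L,S)$ for every proper quotient $Z$. Each composition factor occurs in a proper subobject or in a proper quotient.
\end{proof}

\subsection{Monomials}
For $\ga=(\la,\mu)\in\Gamma^+$, put $X^\ga=\cP_{\la,\mu}$. We call these objects and their shifts \emph{monomials}. Put $X_k=X^{\ga_k}$ and $X=X^\ka$. If all $m_k(\ga)=0$, then $X^\ga$ is invertible.

\begin{prop}\label{monomials}
The object $X^\ga$ is a Cohen--Macaulay sheaf of rank one on $\oGr^\la$, and
\[
X^\ga\star X^{\ga'}\simeq q^{\{\ga,\ga'\}}X^{\ga+\ga'}.
\]
In particular, monomials are real and $\La(X^\ga,X^{\ga'})=-\{\ga,\ga'\}$.
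\end{prop}
\begin{proof}
By \cite[Lemma 3.4]{Dum}, a convolution $\cP_{i_1,\ell_1}\star\dots\star\cP_{i_r,\ell_r}$ with $\ell_1\ge\dots\ge\ell_r$ is a sheaf. We claim that $\cP_{i,\ell-1}\star\cP_{j,\ell}$ is a sheaf too. We may take $\ell=0$. On $\oGr^{\om_i^\vee}$, the line bundle $\cL^{-1}$ is the ideal sheaf of the unique Iwahori Schubert divisor $Z$. The derived direct image of the structure sheaf of a twisted product of Schubert varieties is the structure sheaf of its image, by Bott--Samelson resolutions \cite[Chapter VIII]{Kum}. So our convolution is the ideal sheaf of the image of $Z\widetilde\times\oGr^{\om_j^\vee}$.

Thus $X_j\star X_k$ and its $\bD$-dual are both sheaves. For degree reasons neither has a quotient supported on the boundary of the open orbit. As the generic rank is one, $X_j\star X_k$ is simple. Hence each $X_k$ is real and $\fd(X_j,X_k)=0$. By (R2), (R3) and induction, all products of the $X_k$ and invertible objects are simple. They are identified by \eqref{top fiber}.

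Ordering the factors $\cP_{i,\ell}$ of a monomial by decreasing $\ell$, we see that it is a sheaf. Ordering them by increasing $\ell$, we see that its $\bD$-dual is a sheaf. So it is Cohen--Macaulay.
\end{proof}

For $b\in\Gamma^+$ let $Y^b$ be the dual of $X^b$, with structure maps $X^b\star Y^b\to\mathbf 1\to Y^b\star X^b$, and put $Y_k=Y^{\ga_k}$. Thus
\begin{equation}\label{adjunction}
\begin{aligned}
\Hom(M\star Y^b,N)&=\Hom(M,N\star X^b),\\
\Hom(X^b\star M,N)&=\Hom(M,Y^b\star N).
\end{aligned}
\end{equation}

\begin{lem}\label{Laurent}
For $M\in\cP$ and $N\gg0$, all composition factors of $X^{N\ka}\star M$ are monomials.
\end{lem}
\begin{proof}
By Lemma \ref{decrease} we may assume that $M$ is simple and $\fd(X,M)=0$. Then $X^{N\ka}\star M$ is simple for all $N$. Its label has the form $N\ka+\ga$ for a fixed $\ga$, and this lies in $\Gamma^+$ for large $N$.
\end{proof}

Consider the quantum torus with $\bZ[q^{\pm1}]$-basis $X^\ga$, $\ga\in\Gamma$, and product $X^\ga X^{\ga'}=q^{\{\ga,\ga'\}}X^{\ga+\ga'}$. By the lemma, $\ch M=X^{-N\ka}[X^{N\ka}\star M]$ defines a ring homomorphism from $K_0(\cP)$ to this torus. The \emph{bar involution} is the anti-automorphism of the torus which inverts $q$ and fixes every $X^\ga$.

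\subsection{Q-system}
Put $\cP^+_{i,\ell}=\cP_{2\om_i^\vee,2\ell\om_i}$ and $\cP^-_{i,\ell}=\cP_{2\om_i^\vee-\al_i^\vee,\ell(2\om_i-\al_i)}$. Up to invertible objects, these are $\cP_{i,\ell}\star\cP_{i,\ell}$ and the product of the $\cP_{j,\ell}$ over $j\sim i$. By \cite[Theorem 3.5]{Dum}, up to shifts of the middle terms there are exact sequences
\begin{equation}\label{Qsystem}
\begin{gathered}
0\to q\cP^-_{i,\ell}\to\cP_{i,\ell+1}\star\cP_{i,\ell-1}\to\cP^+_{i,\ell}\to0,\\
0\to q\cP^+_{i,\ell}\to\cP_{i,\ell-1}\star\cP_{i,\ell+1}\to\cP^-_{i,\ell}\to0.
\end{gathered}
\end{equation}
They are stated there for the underlying $G^{sc}(\cO)$-equivariant complexes. The center of $G$ acts on all three terms by the same character, so only the factors $q$ need explanation. For $\ell=0$ the first extension is given by the restriction map of structure sheaves, and \eqref{normalization} gives the factor $q$. The other cases follow by applying $\cL\otimes-$ and $\bD$.

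Put $X'_{(i,0)}=\cP_{i,2}$ and $X'_{(i,1)}=\cP_{i,-1}$. By \eqref{Qsystem} there is $\theta_k\in\Gamma^+$ with $m_j(\theta_k)=n_{kj}$ and the following properties. Up to shift, $X_k\star X_k'$ is an extension of $X^{\theta_k}$ by $qX^{\theta_k+\be_k}$, and $X'_k\star X_k$ is an extension of $X^{\theta_k+\be_k}$ by $qX^{\theta_k}$. Multiply the first by a monomial on the left and the second by a monomial on the right. The results have simple heads by (R3). Hence
\begin{equation}\label{existence}
\Ext^1(X^\ga,q^{m_k(\ga)+1}X^{\ga\pm\be_k})\ne0\qquad\text{if }\ga,\ \ga\pm\be_k\in\Gamma^+.
\end{equation}
The extension with the sign $+$ stays nonsplit under left multiplication by monomials.

\begin{lem}\label{atomic}
Let $b\in\Gamma^+$, and let $f\in\bZ[\Gamma]$ have support contained in that of $\ch Y^b$. Suppose that whenever $m_k(\ga)<0$, the part of $f$ supported on $\ga+\bZ\be_k$ is divisible by $(1+X^{\be_k})^{-m_k(\ga)}$. Then $f$ is a scalar multiple of $\ch Y^b|_{q=1}$.
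\end{lem}
\begin{proof}
Put $q=1$. Let $\Sigma_0$ be the seed with cluster variables $X_k$, with the $\be_k$ as columns of the exchange matrix, and with invertible frozen variables given by a basis of $\bigcap\ker m_k$. The exchange matrix has full rank. The divisibility condition says that $f$ is Laurent in all adjacent seeds. By \cite[Corollary 1.9]{BFZ}, it is Laurent in every seed.

Mutation at all $(i,0)$ replaces $\cP_{i,0}$ by $\cP_{i,2}$. It replaces $\be_{(i,0)},\be_{(i,1)}$ by $(-\al_i^\vee,-\al_i)$, $(\al_i^\vee,2\al_i)$. This is the original seed with all $\ell$ increased by one. So by \eqref{Qsystem} the $\cP_{i,\ell},\cP_{i,\ell+1}$ form a seed $\Sigma_\ell$ for every $\ell\in\bZ$, as in \cite{Ked}. By Subsection \ref{satake}, $y=\ch Y^b$ is a monomial in one of the seeds $\Sigma_{\pm h}$.

Give the variables of that seed, including the frozen ones, real values linearly independent over $\bQ$. This defines a valuation. The two terms of an exchange relation have different values, so linear independence survives mutation. Hence in every seed the value of a Laurent polynomial is the minimum over its support. Using $\Sigma_0$, we find that $f/y$ has nonnegative value. This holds for a dense set of choices of values, so the Laurent polynomial $f/y$ is constant.
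\end{proof}

\section{Localized category and shuffle algebra}

\subsection{Restriction to the torus}
Let $\sH$ be the polynomial algebra generated by elements $p_n(\xi)$ of degree $2n$, where $n\ge1$ and $p_n$ is linear in $\xi\in\Hom(\Gamma,\bC)=\ft^*\oplus\ft$. We declare the generators primitive.

Let $\ga=(\la,\mu)\in\Gamma^+$, and suppose that all composition factors of $M\in\cP$ are shifts of $X^\ga$. The component of $\Gr_T$ through $t^\la$ consists of the points $t^\la\exp(-\sum_{n\ge1}y_nt^{-n}/n)$, with nilpotent coordinates $y_n\in\ft$. Let $\res M$ be the space of sections of the underived restriction of the sheaf $M$ to this component. We let $p_n(\xi)$ act on it as the function $\xi(y_n)$ for $\xi\in\ft^*$, and as $\xi t^n\in\ft[[t]]$ for $\xi\in\ft$. These operators commute, since $T(\cO)$ acts trivially on $\Gr_T$.

We also need translations along the curve. Fix $r\ge1$ and put $R=\bC[z]/z^r$, with $\deg z=2$. The automorphism $t\mapsto t-z$ of $R[[t]]$ acts on $G(\cO)$ and $\Gr$ over $R$. For any $M\in\cP$, let $M_z$ be the translate of $M\otimes R$, regarded as a complex on $\Gr$. Its $z$-adic filtration has quotients $M,q^2M,\dots,q^{2r-2}M$. So $M\mapsto M_z$ is an exact functor from $\cP$ to $R$-flat objects of $\cP$.

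\begin{lem}\label{res}
The functor $\res$ is exact and $\dim\res X^\ga=1$. Up to shift, there is a natural isomorphism of $\sH$-modules $\res(M\star M')\simeq\res M\otimes\res M'$. On $\res X_z^\ga\simeq R$, the element $p_n(\xi)$ acts by $\xi(\ga)z^n$.
\end{lem}
\begin{proof}
Near $t^\la$, the sheaf $M$ is filtered by line bundles on $\Gr^\la$. So restriction to the $T$-stable transversal slice at $t^\la$ is exact. It gives a finite length module on which $T$ acts by the single character $\mu$. This module is scheme-theoretically supported on the $T$-fixed locus of the slice, which is our component of $\Gr_T$. Hence it equals $\res M$.

Restriction to $\Gr_T\widetilde\times\Gr_T$ gives a natural map from $\res(M\star M')$ to the convolution of $\res M$ and $\res M'$ for the torus. The latter is the tensor product of $\sH$-modules. The map is bijective for simple $M,M'$, hence in general by exactness.

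Finally, $\res X^\ga_z$ is supported at the $R$-point $(t-z)^\la$, and $g\in T(\cO)$ acts on it by $\mu(g(z))$.
\end{proof}

\subsection{Extensions between monomials}
\begin{prop}\label{ext}
Let $\ga,\ga'$ be deep. Then $\Ext^1(X^\ga,q^nX^{\ga'})=0$ except in the following cases.
\begin{enumerate}
\item[(a)] $\ga'=\ga\pm\be_k$ and $n=m_k(\ga)+1$. Then the space is one-dimensional.
\item[(b)] $\ga'=\ga\pm\delta_i$ and $n=\{\ga,\delta_i\}$. Then it is at most one-dimensional.
\item[(c)] $\ga'=\ga$ and $n>0$. Then $\res$ embeds it into $\Ext^1_\sH(\bC,\bC)$.
\end{enumerate}
In particular, it vanishes for $n\le0$.
\end{prop}
\begin{proof}
Write $\ga=(\la,\mu)$ and $\ga'=(\la',\mu')$. If $\la,\la'$ are incomparable, an extension is the minimal extension of its restriction to the complement of $\oGr^\la\cap\oGr^{\la'}$. So it splits.

Let $\la'<\la$. Both objects are sheaves, so our space is $\Ext^{1+d_{\la'}-d_\la}$ between these sheaves. It vanishes unless $\la'=\la-\al_i^\vee$, and then it is a space of equivariant homomorphisms. The target is torsion-free on $\oGr^{\la'}$, so a homomorphism is determined by the induced map of fibers at $t^{\la'}$. The transversal singularity of $\oGr^\la$ at this point is Kleinian of type A \cite{MOV}. A rank one Cohen--Macaulay module on such a singularity needs at most two generators. Hence, for fixed $\ga$ and $i$, the dimensions of our spaces add up to at most two, as $\ga'\in\Gamma^+$ and $n$ vary. Both are accounted for by \eqref{existence}, with $\ga'=\ga+\be_{(i,1)}$ and $\ga'=\ga-\be_{(i,0)}$. If $\la'>\la$, fix $\ga'$ and apply the same count to the $\bD$-duals.

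Let $\la'=\la$. An extension is determined by its restriction to the complement of the boundary. There it is an extension of equivariant line bundles on $\Gr^\la$. As $\la$ is regular, $\fs=\ft\oplus\fu$ with $\fu$ pronilpotent. The conormal space of the orbit is $\fs\,dt$. So the action of the ideal of the orbit gives a functional on $(\fs/[\fu,\fs])dt$. If it vanishes, the extension is a vector bundle on the orbit, determined by a functional on $\fu/[\fu,\fu]$. In both cases only the component of $T$-weight $\mu'-\mu$ and $\eta_\la$-weight $n$ matters.

The first space is spanned by the $t^{r-1}\ft\,dt$ with $r\ge1$. The second is spanned by the $t^r\ft$ with $r\ge1$, the $\g_{-\al_i}$, and the $t^{\langle\la,\al_i\rangle}\g_{\al_i}$. The root spaces have $\eta_\la$-weight $\langle\la,\al_i\rangle=\{\ga,\delta_i\}$, which gives (b). The remaining spaces have weight $2r$, and the functionals on them record the action of the $p_r(\xi)$. This gives (c).
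\end{proof}

\subsection{The localized category}
Let $\cM$ be the colimit of the categories $\cP\to\cP\to\cdots$ along the exact functor $X\star-$. We write its objects as $X^{-N\ka}\star M$. It is an abelian category and a right module category over $\cP$. By Lemma \ref{Laurent} it has finite length, and its simple objects are the shifts of
\[
X^\ga:=X^{-N\ka}\star q^{N\{\ka,\ga\}}X^{N\ka+\ga},\qquad\ga\in\Gamma,\quad N\gg0.
\]
The class of $M\in\cP$ in $K_0(\cM)$ is $\ch M$.

The space $\Ext^1_\cM(X^\ga,q^nX^{\ga'})$ is the colimit of the spaces
\[
\Ext^1(X^{N\ka+\ga},q^{n+N\{\ka,\ga'-\ga\}}X^{N\ka+\ga'}).
\]
The cases with the minus sign in Proposition \ref{ext} disappear as $N\to\infty$. Hence the Ext-quiver of $\cM$ has the following arrows starting at $\ga$:
\begin{itemize}
\item loops of positive degrees, finitely many in each degree;
\item for each $k$, one arrow $e_k$ to $\ga+\be_k$, of degree $m_k(\ga)+1$;
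\item for each $i$, at most one arrow $u_i$ to $\ga+\delta_i$, of degree $\{\ga,\delta_i\}$.
\end{itemize}
There are finitely many paths with given ends and degree. By Gabriel's theorem, $\cM$ is the category of finite-dimensional graded modules over a graded quotient $\cB$ of the path algebra. We denote its idempotents by $1_\ga$. Put $\cB_v=\bigoplus_\ga1_{\ga+\be_v}\cB1_\ga$, and call $v$ the \emph{depth}.

By Lemma \ref{res}, the functor $\res$ passes to $\cM$ and gives a homomorphism $\sH\to1_\ga\cB1_\ga$. It is surjective by Proposition \ref{ext}(c). Define the graded module
\[
\cV(\ga)=\cB1_\ga/\cB\sH_+1_\ga=\bigoplus_v\cV(\ga)_v,
\]
where $\sH_+$ is the augmentation ideal. We denote its generator by $1$.

For $b\in\Gamma^+$, the functor $-\star X^b$ is exact and permutes the simple objects of $\cM$. Hence $Z\mapsto1_{\ga+b}(Z\star X^b)$ is isomorphic to $Z\mapsto q^{\{\ga,b\}}1_\ga Z$, since both functors are represented by the same pro-projective cover. So $-\star X^b$ is restriction along an algebra endomorphism $\sigma^b$ of $\cB$ with $\sigma^b(1_{\ga+b})=1_\ga$. It is unique up to conjugation by scalars on the idempotents. By Lemma \ref{res} it is the identity on $\sH$. Comparing the gradings, we get
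\begin{equation}\label{degrees}
\deg\sigma^b(e_k)1_\ga=m_k(\ga)+1+2m_k(b),\qquad\deg\sigma^b(u_i)1_\ga=\{\ga+2b,\delta_i\}.
\end{equation}
We write $\sigma_j=\sigma^{\ga_j}$.

By \eqref{adjunction}, the functor $-\star Y^b$ is left adjoint to restriction along $\sigma^b$. Thus, up to shift,
\begin{equation}\label{universal}
X^{\ga+b}\star Y^b\simeq\cV(\ga)\Big/\Big(\sum_k\cB\sigma^b(e_k)1+\sum_i\cB\sigma^b(u_i)1\Big).
\end{equation}
Indeed, the left side is the largest finite-dimensional graded quotient of the right side. But such quotients separate the elements of the right side, as one sees by truncating in depth and degree. In particular, the right side is finite-dimensional.

We shall test relations in $\cB$ on the following deformations.

\begin{lem}\label{deformation}
Let $Z\in\cM$, $\ga\in\Gamma$ and $d\ge0$. There exist a graded local Artin algebra $R$, a homomorphism $\chi:\sH[x]\to R$ injective in degrees $\le d$, and an $R$-free deformation $\tilde Z$ of $Z$ with the following property. Put $w=\chi(x)$. Each $1_{\ga+\be}\tilde Z$ has an $R$-basis in which $p_n(\xi)$ is triangular, with diagonal entries $\chi(p_n(\xi))+\xi(\be)w^n$.
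\end{lem}
\begin{proof}
Write $Z=X^{-N\ka}\star Z'$, where all composition factors of $Z'$ are deep monomials. Choose $\nu_1,\dots,\nu_m\in\Gamma^+$ whose sum has the form $N'\ka$, so that each member of some basis of $\Gamma\otimes\bQ$ occurs among them at least $d$ times. Up to shift, put
\[
\tilde Z=X^{-(N+N')\ka}\star X^{\nu_1}_{z_1}\star\dots\star X^{\nu_m}_{z_m}\star Z'_w,
\]
with all variables truncated in a large degree. The composition series of $Z'$ and Lemma \ref{res} give the triangular form, with $\chi(p_n(\xi))=\sum_s\xi(\nu_s)z_s^n+\xi(N\ka+\ga)w^n$. Injectivity follows from the algebraic independence of power sums.
\end{proof}

\subsection{Relations}
By \eqref{universal}, the object $Y^b$ is a cyclic $\cB$-module whose top is $X^{-b}$. We measure depth in such modules from the top.

\begin{lem}\label{low terms}
\begin{enumerate}
\item[(a)] The map $\sigma_j$ is surjective on $\cB_v$ if $v_j=0$.
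\item[(b)] The module $Y_l$ has dimension one in depth $l$. It vanishes in depth $k$ for $k\ne l$, and in depth $k+l$ whenever $n_{lk}=0$. The latter includes the case $k=l$.
\end{enumerate}
\end{lem}
\begin{proof}
The head of $X_j\star Y_j$ and the socle of $Y_j\star X_j$ are both $\mathbf 1$. So $\La(X_j,Y_j)=0$ by (R3). By Lemma \ref{decrease}, every other composition factor $L'$ of $X_j\star Y_j$ has $\La(X_j,L')<0$. If $X^{\be_v}$ occurs in $\ch L'$, then (R1), (R2) and Proposition \ref{monomials} give $-v_j\le\La(X_j,L')<0$. Hence $Y_j$ vanishes in all depths $v\ne0$ with $v_j=0$.

Let $J$ be the ideal generated by the arrows in the subalgebra $\bigoplus_{v_j=0}\cB_v$. By what we just proved and \eqref{universal}, $J=\sigma_j(J)+J^2$. This proves (a).

By \eqref{adjunction}, the surjection from $X_l\star X_l'$ onto $X^{\theta_l}$ gives an embedding of a shift of $X_l'$ into $Y_l\star X^{\theta_l}$. In $\cM$ the image has dimension one in depths $0$ and $l$, and vanishes in other depths. It contains the top, hence contains $\sigma^{\theta_l}(\cB)1$. By (a), the map $\sigma^{\theta_l}$ is surjective in depth $l$, and in depth $k+l$ if $n_{lk}=0$. This proves (b).
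\end{proof}

Given elements $e_{k,m}\in\cB_k$ for $m\ge0$ and a word $\bk=(k_1,\dots,k_n)$, define a linear map $e_\bk:\bC[x_1,\dots,x_n]\to\cB$ by
\[
x_1^{m_1}\cdots x_n^{m_n}\mapsto e_{k_n,m_n}\cdots e_{k_1,m_1}.
\]
We say that $x_s$ has color $k_s$. For $v=k_1+\dots+k_n$, let $\sS_v$ be the ring of polynomials symmetric in the variables of each color. The sign $\doteq$ means equality after multiplication by each $1_\ga$, up to a nonzero scalar which may depend on $\ga$.

\begin{prop}\label{relations}
The algebra $\cB$ is generated by the $\sH1_\ga$ and the $e_k$. There are elements $e_{k,m}$, with $e_{k,0}=e_k$, such that:
\begin{enumerate}
\item[(i)] $[p_n(\xi),e_{k,m}]=\xi(\be_k)e_{k,m+n}$;
\item[(ii)] $\sigma^b(e_{k,m})\doteq e_{k,m+m_k(b)}$;
\item[(iii)] $e_k^2=0$, and $e_{(l,k)}(1)\doteq e_{(k,l)}((x_1-x_2)^{n_{kl}})$ if $k\ne l$ and $n_{lk}=0$;
\item[(iv)] $\sH$ acts on $\cV(\ga)_v$ through the surjection $\sH\to\sS_v$, $p_n(\xi)\mapsto\sum_s\xi(\be_{k_s})x_s^n$, and $\cV(\ga)_v$ is a finitely generated $\sS_v$-module of positive rank.
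\end{enumerate}
\end{prop}
\begin{proof}
Fix $\ga$ and write $\cV=\cV(\ga)$.

\emph{Step 1: the elements $e_{k,m}$.} Let $Z$ be the nonsplit extension of $X^\ga$ by a shift of $X^{\ga+\be_k}$. Both components of $\tilde Z$ are free of rank one, and $e_k$ takes a generator to a generator. Let $d\to\infty$ in Lemma \ref{deformation}. We obtain a surjection
\[
\cB_k1_\ga=\sH e_k\sH1_\ga\to\sH[x],\qquad e_k\mapsto1.
\]
It turns right and left multiplication by $p_n(\xi)$ into multiplication by $p_n(\xi)$ and $p_n(\xi)+\xi(\be_k)x^n$, respectively.

By \eqref{degrees} and \eqref{universal}, the space $\cV_k$ agrees in its $2r$ lowest degrees with the depth $k$ part of $X^{\ga+r\ga_k}\star Y_k^{\star r}$. By Lemma \ref{low terms}(b) and multiplicativity of $\ch$, this part has graded dimension $1+q^2+\dots+q^{2r-2}$, up to shift. So $\cV_k$ has the Hilbert series of $\bC[x]$. By the graded Nakayama lemma, our surjection is bijective. Let $e_{k,m}$ correspond to $x^m$. Then (i) holds.

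\emph{Step 2: proof of (ii).} Since $\sigma^b$ fixes $\sH$, we may take $m=0$. For $j\ne k$, the claim for $\sigma_j$ follows from \eqref{degrees} and Lemma \ref{low terms}(a). The same argument applies to invertible monomials. It remains to consider $\sigma_k$.

By \eqref{degrees}, $\sigma_k(e_k)1_\ga=ce_{k,1}+e_kp$, where $c\in\bC$ and $p\in\sH$ has degree 2. Take $Z$ as in Step 1 and $Z'$ as in the proof of Lemma \ref{deformation}. The extension $Z'\star X_k$ splits, because its weight is not the one allowed by Proposition \ref{ext}(a). Hence $(\tilde Z/w\tilde Z)\star X_k$ is the direct sum of its two components. So $\sigma_k(e_k)$ kills $\tilde Z/w\tilde Z$, and $p=0$. The module \eqref{universal} is finite-dimensional, so $c\ne0$.

\emph{Step 3: generation.} The module $Y_l$ vanishes in depth $2l$. By \eqref{universal}, $e_l^21\in\cB_le_{l,1}1$. The element $e_l^21_\ga$ has the lowest possible degree in $\cB_{2l}1_\ga$, so it is zero.

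Now let $k\ne l$ and $n_{lk}=0$. By Lemma \ref{low terms}(b), the module $Y_l^{\star r}$ vanishes in depth $k+l$ for all $r$. Take $b=r\ga_l$ in \eqref{universal}. Among the relations of depth at most $k+l$, all but $e_k1$ have degrees tending to infinity with $r$. So $\cV_{k+l}=\cB_le_k1$, and $\cB_{k+l}=\cB_l\cB_k$ by the Nakayama lemma. Taking $l=(i,0)$ and $k=(i,1)$, we see that there are no arrows $u_i$.

\emph{Step 4: proof of (iv).} By (i) and Step 3, $\cV_v$ is spanned by the $e_\bk(f)1$, and $\sH$ acts as stated. So $\cV_v$ is finitely generated over $\sS_v$. It surjects onto the depth $v$ part of $X^{\ga+r\ka}\star(Y^\ka)^{\star r}$. By multiplicativity of $\ch$, this part lies in degrees $O(r)$. Its dimension is at least $\prod_k\binom r{v_k}$, because $Y^\ka$ is nonzero in each depth $k$. This grows as $r^{|v|}$, so $\cV_v$ has Krull dimension $|v|=\dim\sS_v$.

\emph{Step 5: the remaining relation.} Let $k\ne l$, $n_{lk}=0$ and $n=n_{kl}$. By Step 3,
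\[
e_{(l,k)}(1)1_\ga=e_{(k,l)}(p)1_\ga
\]
for some $p\in\sH[x_1,x_2]$ of degree $2n$, with coefficients from $\sH$ written on the right. Let $\bar p$ be the reduction of $p$ modulo $\sH_+$. By Steps 3 and 4, the map $f\mapsto e_{(k,l)}(f)1$ identifies $\bC[x_1,x_2]$ with $\cV_{k+l}$.

Take $Z=X^{\ga+\ga_k}\star Y_k$. By \eqref{universal}, its depth $k+l$ part is $\bC[x_1,x_2]/(x_1,\bar p)$. This is finite-dimensional, so $\bar p\ne0$ and this part equals $\bC[x_2]/x_2^n$.

Consider $\tilde Z$, with generator $1$ in depth zero. Here $e_{k,m}1=w^me_k1$. The depth $k+l$ part is free of rank $n$ over $R$, and is generated by $e_le_k1$ over $R[x_2]$. The action of $x_2$ is expressed through $p_1(\xi)$ by (i). By Lemma \ref{deformation} it is triangular with diagonal $w$. So this part is $R[x_2]/(x_2-w)^n$. On the other hand, $\tilde Z$ vanishes in depth $l$, so $e_{(l,k)}(1)1=0$. Hence the image of $p$ in $R[x_2]$, with $x_1\mapsto w$, is divisible by $(x_2-w)^n$. By degree and injectivity of $\chi$, the polynomial $p$ is a scalar multiple of $(x_1-x_2)^n$. The scalar is nonzero because $\bar p\ne0$.
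\end{proof}

For a word $\bk$ of depth $v$, define the shuffle product
\[
\sh_\bk(f)=\operatorname{Sym}\Big(f\prod_{s<t}(x_s-x_t)^{n_{k_tk_s}-\delta_{k_sk_t}}\Big)\in\sS_v,
\]
where Sym is the sum over color-preserving permutations of the variables.

\begin{cor}\label{shuffle}
There are a linear map $\cV(\ga)_v\to\sS_v$ and nonzero scalars $c_\bk$ such that $e_\bk(f)1\mapsto c_\bk\sh_\bk(f)$ for all $\bk$ and $f$.
\end{cor}
\begin{proof}
Commuting the relations (iii) with $\sH$, we may multiply the first by any symmetric polynomial and the second by any polynomial. Extend scalars to the fraction field of $\sS_v$. Fix a word $\bk_0$ in which equal letters are adjacent. The second relation expresses every $e_\bk(f)1$ through $e_{\bk_0}$, by the same formula as for $\sh$, up to a nonzero scalar. The first relation shows that $f\mapsto e_{\bk_0}(f)1$ factors through antisymmetrization in each color, whose image is one-dimensional. By (iv) this map is nonzero. Hence the localization of $\cV(\ga)_v$ can be identified with the fraction field so that $e_{\bk_0}(f)1=\sh_{\bk_0}(f)$.
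\end{proof}

\subsection{Simple objects}
\begin{prop}\label{simples}
For each $g\in\Gamma$ there is a unique simple $L_g\in\cP$ whose head in $\cM$ is $X^g$. Every simple object is a shift of some $L_g$. If $g=a-b$ with $a,b\in\Gamma^+$, then in $\cM$
\[
L_g\simeq\sigma^a(\cB)1\subset q^{-\{a,b\}}Y^b\star X^a.
\]
\end{prop}
\begin{proof}
Let $L\in\cP$ be simple. By (R3), all $X^{N\ka}\star L$ have simple heads, so $L$ has a simple head in $\cM$. Suppose it is $X^g$. Then for $b=N\ka$, $N\gg0$, and $a=b+g$, there is a nonzero map from $X^b\star L$ to a shift of $X^a$. By \eqref{adjunction}, $L$ embeds into a shift of $Y^b\star X^a$.

Conversely, let $a,b\in\Gamma^+$ be arbitrary and let $L$ be a simple subobject of $Y^b\star X^a$. By \eqref{adjunction}, the head of $L$ in $\cM$ is a shift of $X^{a-b}$. So $L$ is generated as a $\cB$-module by the one-dimensional depth zero part of $Y^b\star X^a$. This proves existence and the formula. It also proves uniqueness, since any two simple subobjects of $Y^b\star X^a$ intersect.
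\end{proof}

In particular, $\ch L_g$ is $X^g$ plus terms $X^{g+\be_v}$ with $v\ne0$. So $\ch$ is injective on $K_0(\cP)$.

\section{Framed quiver moduli}

\subsection{Multiplicity of the skyscraper}
Let $a,b,v\in\bN^K$. Consider representations $V$ of $Q$ of dimension $v$, together with maps $\mathsf i_k:\bC^{b_k}\to V_k$ and $\mathsf j_k:V_k\to\bC^{a_k}$. Let $\fM_0(v)=\fM_0(v;a,b)$ be the affine quotient of this space by $\prod GL(V_k)$. Let $\fM(v)=\fM(v;a,b)$ be the quotient of the open set where the image of $\mathsf i$ generates $V$. If nonempty, it is smooth of dimension
\[
d(v;a,b)=(a+b)\cdot v+\sum_{k,l}n_{kl}v_kv_l-\sum_kv_k^2.
\]
The map $\pi:\fM(v)\to\fM_0(v)$ is projective, and scaling all maps contracts $\fM_0(v)$ to the origin. For $a=0$ we write $\fH(v)\to\fN(v)$ for this map. The space $\fN(v)$ parametrizes semisimple representations of $Q$, and $\fM(v)$ is a vector bundle over $\fH(v)$ of rank $a\cdot v$. The cohomology of $\fH(v)$ is generated by Chern classes of the $V_k$. All of this holds for an arbitrary quiver; see \cite{ER,Fra}.

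By the decomposition theorem \cite{BBD}, $R\pi_*\bQ[d(v;a,b)]$ is a direct sum of shifted simple perverse sheaves. Let $c_v(a,b)\in\bN[q^{\pm1}]$ be the multiplicity in it of the skyscraper $\delta_0$ at the origin, with $q$ recording cohomological degree. It is invariant under $q\mapsto q^{-1}$ by Verdier duality.

\begin{prop}\label{words}
Evaluate $\sS_v$ on the Chern roots of the $V_k$. Then $c_v(a,b)$ is the graded dimension of the subspace of $H^{\bullet+d(v;a,b)}(\fH(v),\bC)$ spanned by all classes $\sh_\bk(f\prod_sx_s^{a_{k_s}})$. Moreover, the class $\sh_\bk(f)$ vanishes if $x_1^{b_{k_1}}$ divides $f$.
\end{prop}
\begin{proof}
For a simple perverse sheaf other than $\delta_0$, the map from the costalk at $0$ to the stalk at $0$ vanishes for degree reasons. So $c_v(a,b)$ is the graded rank of the map $H_\bullet(F)\to H^\bullet(F)$, where $F=\pi^{-1}(0)$. The fiber $F$ is the locus of nilpotent representations in $\fH(v)$, and $H^\bullet(F)=H^\bullet(\fH(v))$ by contraction. Our map is the Gysin map to $\fH(v)$, followed by multiplication by the Euler class of the bundle $\fM(v)$. This class is $\pm\prod_sx_s^{a_{k_s}}$.

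Let $F_\bk$ parametrize points of $F$ with a composition series whose factors, from the top, are the vertex simples $S_{k_1},\dots,S_{k_n}$. To add $S_k$ at the bottom of $V'$ is to choose a hyperplane in the kernel of the surjection
\begin{equation}\label{incoming}
\bC^{b_k}\oplus\bigoplus_{l\to k}V'_l\to V'_k.
\end{equation}
So $F_\bk$ is a tower of projective bundles starting with $\bP^{b_{k_1}-1}$. Its cohomology is generated by the Chern classes $x_s$ of the factors, and $x_1^{b_{k_1}}=0$.

The $F_\bk$ jointly surject onto $F$. The cohomology of $F$ is pure, being that of both a projective and a smooth variety. Hence $\bigoplus_\bk H_\bullet(F_\bk)\to H_\bullet(F)$ is onto.

Finally, $F_\bk$ is a regular zero locus in the bundle of complete flags in the $V_k$ over $\fH(v)$, with Euler class $\prod_{s<t}(x_s-x_t)^{n_{k_tk_s}}$. Integrating along the flags, we find that $f\in H^\bullet(F_\bk)$ has direct image $\pm\sh_\bk(f)$.
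\end{proof}

\begin{prop}\label{divisibility}
Fix $k$ and all $v_l$ with $l\ne k$. Suppose that $r=b_k-\sum_l(n_{kl}-n_{lk})v_l$ is positive. Then the polynomial $\sum_{v_k}c_v(0,b)|_{q=1}\,y^{v_k}$ is divisible by $(1+y)^r$.
\end{prop}
\begin{proof}
The cohomology of $\fH(v)$ is even. So $c_v(0,b)|_{q=1}$ is the coefficient of $\delta_0$ in the class of $R\pi_!\bQ$, expanded in the basis of simple perverse sheaves. This coefficient is additive under stratifications of the source.

Stratify $\fH(v)$ by $n=\dim\Hom(S_k,V)$. Passing to $V'=V/S_k^{\oplus n}$ maps a stratum onto the open set in $\fH(v')$ where $\Hom(S_k,V')=0$. This map is compatible with the embedding $\fN(v')\subset\fN(v)$. It is the bundle of codimension $n$ subspaces in the kernel of \eqref{incoming}, which has rank $D=b_k+\sum_ln_{lk}v_l-v_k'$. Hence our polynomial is an integer combination of the terms $y^{v'_k}(1+y)^D$. On the open set in question $v'_k\le\sum_ln_{kl}v_l$, so $D\ge r$.
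\end{proof}

\subsection{Strata}
For $u\in\bN^K$ put
\[
a^u_k=a_k+\sum_ln_{kl}u_l-u_k,\qquad b^u_k=b_k+\sum_ln_{lk}u_l-u_k.
\]
Note that $a_k^u-b_k^u=a_k-b_k+m_k(\be_u)$.

\begin{prop}\label{strata}
There are Laurent polynomials $P_u$, depending on $a,b$ but not on $v$, such that
\[
q^{-a\cdot v}c_v(0,b)=\sum_{u\le v}P_u\,c_{v-u}(a^u,b^u).
\]
Here $P_0=1$ and $P_u\in q^{-1}\bN[q^{-1}]$ for $u\ne0$. Also, $P_u=0$ unless $a^u,b^u\in\bN^K$.
\end{prop}
\begin{proof}
Add to $Q$ a vertex $\infty$, with $b_k$ arrows $\infty\to k$ and $a_k$ arrows $k\to\infty$. Then $\fM_0(v)$ parametrizes semisimple representations of dimension $(v,1)$. Such a representation has the form
\[
T_\infty\oplus T_1^{\oplus r_1}\oplus\dots\oplus T_m^{\oplus r_m}\oplus\bigoplus_kS_k^{\oplus w_k}.
\]
Here $T_\infty$ is simple of some dimension $(u,1)$, and the $T_s$ are distinct non-nilpotent simple representations of $Q$, of dimensions $u_s$. Fixing the dimensions and multiplicities defines a stratum $S$. We call it \emph{regular} if $m=0$. The closure of a regular stratum is $\fM_0(u)$, and we write $IC_u$ for its intersection complex.

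By Luna's slice theorem \cite{LP,ER}, \'etale locally near a point of $S$ the map $\pi$ is the analogous map for the Ext-quiver of the simple summands. It is locally trivial along $S$. So the simple summands of $R\pi_*\bQ$ have the form $IC(S,\mathcal E)$ for local systems $\mathcal E$.

Let $\tilde S\to S$ be the finite cover given by ordering the $T_s$. We claim that $\mathcal E$ is constant on $\tilde S$. Let $p$ be the map to $\fM_0(v)$ from the stack of all framed representations. The stalk of $R^np_*\bQ$ at a point is $H^n$ of the classifying space of its stabilizer. Over $\tilde S$, the stabilizers are identified with a fixed product of general linear groups, up to inner automorphisms. So $R^np_*\bQ$ is constant on $\tilde S$. The restriction map $R^np_*\bQ\to R^n\pi_*\bQ$ is onto, since Chern classes generate the cohomology of the local model. This proves the claim.

For a regular stratum we have $\tilde S=S$. The Euler form gives $\dim\Ext^1(T_\infty,S_k)=b^u_k$ and $\dim\Ext^1(S_k,T_\infty)=a^u_k$. So the local model is the product of $\fM(v-u;a^u,b^u)$ with an affine space. Therefore
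\begin{equation}\label{decomposition}
R\pi_*\bQ[d(v;a,b)]=\bigoplus_uc_{v-u}(a^u,b^u)\cdot IC_u\ \oplus\ (\text{terms from non-regular strata}).
\end{equation}

Let $\iota:\fN(v)\to\fM_0(v)$ be the locus $\mathsf j=0$. Its preimage under $\pi$ is $\fH(v)$. So $\iota^*$ of the left side of \eqref{decomposition} is a semisimple complex, in which $\delta_0$ has multiplicity $q^{-a\cdot v}c_v(0,b)$. Taking $v=u$, we see that $\iota^*IC_u$ is semisimple whenever the regular stratum exists. Let $P_u$ be the multiplicity of $\delta_0$ in it, and put $P_u=0$ if there is no such stratum. For $u\ne0$ the stalk of $IC_u$ at $0$ lies in negative degrees, so $P_u\in q^{-1}\bN[q^{-1}]$.

It remains to see that non-regular strata contribute nothing. The direct sum map
\[
\fM_0(u)\times\fN(u_1)\times\dots\times\fN(u_m)\to\overline S
\]
is finite, since it is a map of cones and the preimage of the origin is a point. By the claim above, $IC(S,\mathcal E)$ is a summand of the direct image of $IC_u\boxtimes IC_{\fN(u_1)}\boxtimes\dots\boxtimes IC_{\fN(u_m)}$. By base change, $\iota^*IC(S,\mathcal E)$ is a summand of the same expression with $\iota^*IC_u$ in place of $IC_u$. The support of each simple summand of it has dimension at least $\dim\fN(u_1)>0$. So none of them is $\delta_0$.
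\end{proof}

\section{Main results}

For $a,b\in\Gamma^+$, we write $c_v(a,b)$ for the polynomial attached to the vectors $(m_k(a))_k$ and $(m_k(b))_k$.

\begin{thm}\label{character}
For all $a,b\in\Gamma^+$,
\[
\ch L_{a-b}=\sum_vc_v(a,b)X^{a-b+\be_v}.
\]
The objects $L_g$ are exactly the simple objects of weight zero, and their classes are bar-invariant.
\end{thm}
\begin{proof}
Corollary \ref{shuffle} gives a linear map
\[
\cV(-b)\to\bigoplus_vH^{\bullet+d(v;0,b)}(\fH(v),\bC).
\]
It preserves degrees, because both $e_\bk(1)1$ and $\sh_\bk(1)$ have degree
\[
\sum_t\Big(1-m_{k_t}(b)+\sum_{s<t}m_{k_t}(\be_{k_s})\Big).
\]
By \eqref{universal} and Proposition \ref{relations}, the kernel of $\cV(-b)\to Y^b$ is spanned by the $e_\bk(f)1$ with $f$ divisible by $x_1^{m_{k_1}(b)}$. By Proposition \ref{words}, our map factors through $Y^b$, and its image has character $\sum_vc_v(0,b)X^{-b+\be_v}$.

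At $q=1$ this character is a Laurent polynomial whose support lies in that of $\ch Y^b$. By Proposition \ref{divisibility} it satisfies the hypothesis of Lemma \ref{atomic}. Comparing top terms, we see that it equals $\ch Y^b|_{q=1}$. Hence our map is injective on $Y^b$.

By Propositions \ref{simples} and \ref{relations}(ii), the module $L_{a-b}$ is the span in $Y^b$ of the vectors $e_\bk(f\prod_sx_s^{m_{k_s}(a)})1$. Its degrees in depth $v$ are lowered by $\{a,\be_v\}=d(v;a,b)-d(v;0,b)$. Now Proposition \ref{words} gives the formula, and bar-invariance follows.

Finally, let $L_g=q^n\cP_{\la,\mu}$. By \eqref{top fiber}, the coefficient of $X^{(\la,\mu)}$ in $\ch L_g$ is $q^n$. Bar-invariance forces $n=0$.
\end{proof}

By the relative hard Lefschetz theorem \cite{BBD}, every coefficient of $\ch\cP_{\la,\mu}$ is therefore the character of a representation of $SL_2$. This is the strong positivity property of \cite{GMN} for these objects in the seed $\Sigma_0$.

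For $a,b\in\Gamma^+$ put
\[
\Delta_{a,b}=q^{\{a,b\}}X^a\star Y^b,\qquad\nabla_{a,b}=q^{-\{a,b\}}Y^b\star X^a.
\]
Their classes are products of classes $[\cP_{i,\ell}]$ and invertible classes. So they are computed by the recursion \eqref{Qsystem}.

\begin{thm}\label{KL}
With $P_u$ as in Proposition \ref{strata}, one has
\[
[\nabla_{a,b}]=[L_{a-b}]+\sum_{u\ne0}P_u(q)[L_{a-b+\be_u}],\qquad
[\Delta_{a,b}]=[L_{a-b}]+\sum_{u\ne0}P_u(q^{-1})[L_{a-b+\be_u}].
\]
For each $g\in\Gamma$ choose $a,b\in\Gamma^+$ with $g=a-b$, and put $\Delta_g=\Delta_{a,b}$. Then $\ch L_g$ is the unique bar-invariant element of
\[
\ch\Delta_g+\sum_{u\ne0}q\bZ[q]\ch\Delta_{g+\be_u},
\]
where the sum may be infinite and is understood as a formal series in the $X^{\be_k}$.
\end{thm}
\begin{proof}
We have $Y^b=L_{-b}$. So Theorem \ref{character} gives
\[
\ch\nabla_{a,b}=\sum_vq^{-\{a,\be_v\}}c_v(0,b)X^{a-b+\be_v}.
\]
Substitute Proposition \ref{strata}. If $P_u\ne0$, then $a-b+\be_u$ is a difference of two elements of $\Gamma^+$ on which the $m_k$ take the values $a^u_k$ and $b_k^u$. By Theorem \ref{character}, the coefficient of $P_u$ is then $\ch L_{a-b+\be_u}$. This proves the first formula. The sum is finite, since $\nabla_{a,b}$ has finite length and expansions in the $\ch L_g$ are unique. The second formula follows by applying the bar involution.

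Inverting the unitriangular system of second formulas shows that $\ch L_g$ lies in the stated set. The difference of two bar-invariant elements of this set is a combination of the $\ch L_{g+\be_u}$ with bar-invariant coefficients in $q\bZ[q]$. So it is zero.
\end{proof}

\begin{thm}\label{purity}
One has $\Ext^1(\cP_{\la,\mu},q^n\cP_{\la',\mu'})=0$ for all $n\le0$. Consequently, every $M\in\cP$ has a unique finite filtration by subobjects $M_{\ge n}$ such that $M_{\ge n}/M_{\ge n+1}$ is a direct sum of simple objects of weight $n$. All morphisms are strictly compatible with these filtrations.
\end{thm}
\begin{proof}
The second assertion follows formally from the first \cite[Section 4.1]{BGS}. By Proposition \ref{ext}, both assertions already hold for objects whose composition factors are deep monomials. In such an object, a factor of maximal weight is a subobject, and a factor of minimal weight is a quotient.

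Suppose that $0\to q^nL_{g'}\to E\to L_g\to0$ is nonsplit and $n\le0$. Take $b=N\ka$ with $N\gg0$. All composition factors of $E\star X^b$ and $X^b\star E$ are deep monomials, as their classes show. A term $q^rX^\ga$ of $\ch E$ gives a factor of weight $r-N\{\ka,\ga\}$ in the first object, and one of weight $r+N\{\ka,\ga\}$ in the second.

Suppose first that $\{\ka,g\}<\{\ka,g'\}$. Then the factor of $E\star X^b$ coming from the top term of $L_g$ has strictly maximal weight. So it is a subobject, and it maps nontrivially to $L_g\star X^b$. By \eqref{adjunction}, we get a map $\Delta_{g+b,b}\to E$ whose composition with $E\to L_g$ is nonzero. As $E$ is nonsplit, this map is onto. So $q^nL_{g'}$ is a composition factor of $\Delta_{g+b,b}$. Theorem \ref{KL} gives $n>0$, a contradiction.

Suppose now that $\{\ka,g\}\ge\{\ka,g'\}$. Since $n\le0$, the factor of $X^b\star E$ coming from the top term of $q^nL_{g'}$ has minimal weight. The layer of minimal weight is semisimple. So there is a map from $X^b\star E$ onto this factor which is nonzero on $X^b\star q^nL_{g'}$. By \eqref{adjunction}, we get a map $E\to q^n\nabla_{g'+b,b}$ which is nonzero on $q^nL_{g'}$. As $E$ is nonsplit, this map is injective. By Theorem \ref{KL}, all composition factors of $q^n\nabla_{g'+b,b}/q^nL_{g'}$ have weight less than $n$, hence negative. But $L_g$ has weight zero, a contradiction.
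\end{proof}

\begin{rem}\label{other groups}
Theorem \ref{purity} also holds in the setting of \cite{Dum} with loop rotation added, that is, for $G^{sc}(\cO)\rtimes\bC^\times$-equivariant sheaves on the affine Grassmannian of the adjoint group. Indeed, a component of $\Gr$ is the product of a component of that Grassmannian with an infinitesimal factor on which $G(\cO)$ acts trivially. Take an object on which $Z(G^{sc})$ acts by a character, extend this character to the center of $G$, and push the object forward to $\Gr$. This functor is exact and preserves simple objects and differences of weights. Direct image along the projection is a left inverse to it, so it is injective on $\Ext^1$.
\end{rem}

\end{document}
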